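# Polynomial-time clustering of Gaussian mixtures at the conjectured computational threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time algorithm that clusters $n$ points from any balanced mixture of $K$ isotropic Gaussians in $\mathbb R^d$, with no assumption on the means beyond their minimum distance $\Delta$. For $d\ge K$ it succeeds, up to logarithmic factors, once
$$\Delta^2\gtrsim 1+\min\Big\{\sqrt d,\ \sqrt{dK^2/n}+K/n^{1/4}\Big\}.$$
This matches the known low-degree lower bounds and proves a conjecture of Carpentier and Verzelen. We also prove, in a stronger form, their conjecture that $n\ge K^3d$ observations always suffice at subpolynomial separation. Finally, we attain the minimax misclustering rate $e^{-(1-o(1))\Delta^2/8}$ at the same threshold, provided $\Delta^2\gg dK/n$.

## 1. Introduction

We observe
$$Y_i=\theta_i+Z_i\in\mathbb R^d,\qquad i=1,\dots,n,$$
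where the $Z_i$ are independent $N(0,I_d)$ and the means $\theta_i$ are deterministic. A *cluster* is a maximal set of indices with the same mean, and $\Delta$ is the least distance between distinct means.

The algorithm is given an integer $K\ge2$ that bounds the number of clusters. A cluster is *large* if it has at least $n/K$ elements. If there are $k$ clusters of size at least $\beta n/k$, all are large for $K=\lceil k/\beta\rceil$.

Zhang and Zhou [ZZ], improving on [LZZ], showed that spectral clustering attains the minimax misclustering rate $e^{-(1+o(1))\Delta^2/8}$ of [LZ]. For balanced clusters they require $n\gtrsim K^4$ and $\Delta^2\gg K^7(1+d/n)^2$. They note that the dependence on $K$ and on the dimension appears suboptimal. We study the question behind this: how much separation does any polynomial-time method need?

### Best previous results

Here clusters are balanced, and $\gtrsim$, $\lesssim$ hide logarithmic factors. Put $\kappa=\min\{1,K^2/n\}$.

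**Without computational limits**, the threshold for $\Delta^2$ is of order $\max\{\log K,\sqrt{dK\log K/n}\}$ [EGV1].

**Algorithms for arbitrary means.** Spectral and distance-based methods succeed when $\Delta^2\gtrsim\min\{\sqrt d,\sqrt{dK^2/n}+\sqrt K\}$ [VW, EGV2]. Liu and Li [LL] reach $\Delta^2\ge(\log K)^{1+c}$, but need $n\ge(dK)^{C/c}$ for a large unspecified $C$. Diakonikolas and Kane [DK] reach $\Delta^2\ge C\log K$ with polynomially many samples when all distances between means are comparable. Do and Dao [DD] give a polynomial-time density estimator without separation.

**Lower bounds for $d\ge K$.** By [EGV1, EGV2, CV1], there are priors on the means for which low-degree polynomials fail when
$$\Delta^2\lesssim 1+\min\Big\{\sqrt d,\ \sqrt{dK^2/n}+K/n^{1/4}\Big\}.\tag{1}$$
Carpentier and Verzelen matched this for their own prior, in which the means are orthogonal or opposite. They conjectured that it is attainable in polynomial time for all means [CV1, Conjecture 1].

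**Lower bounds for $d<K$.** Let $K=d^{p/2}$ and let the means be independent Gaussians. By [CV2], low-degree polynomials fail when
$$\Delta^2\lesssim\sqrt d\,\kappa^{1/\lceil p\rceil}.\tag{2}$$
For this prior and noninteger $p$, that paper gives a low-degree polynomial matching (2) up to a subpolynomial factor. It also shows that symmetrizing the means makes the problem harder. It conjectures that $n\ge K^3d$ suffices at subpolynomial separation for every configuration of means.

### New results

Let $d_1=d$ and $d_r=\min\{d,K^{1/(r-1)}\}$ for $r\ge2$. Define
$$\omega=\omega(n,d,K)=\max\Big\{1,\ \sup_{r\ge1}\sqrt{d_r}\,\kappa^{1/(2r)}\Big\}.\tag{3}$$
This is nondecreasing in $d$.

The letters $C,c$ denote positive absolute constants. Our algorithms are randomized. They use $(nd)^{C}$ real arithmetic operations, random draws and eigendecompositions of matrices of polynomial size.

**Theorem 1 (clustering).** Suppose that all clusters are large and $\Delta^2\ge C(\log n)^{20}\omega$. Then a polynomial-time algorithm recovers the partition exactly with probability at least $1-n^{-10}$.

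Both conjectures follow. If $n\le K^2$, then $\omega=\sqrt d$. Otherwise the $r$th term of (3) is $(K^2d_r^r/n)^{1/(2r)}$.

* If $d\ge K$, then $d_r^r\le K^2=d_2^2$ for all $r\ge2$. So $\omega$ is within a constant factor of the right side of (1). **This proves the conjecture of [CV1].**
* We always have $d_r^r\le Kd$. So $\omega=1$ when $n\ge K^3d$. **This proves the conjecture of [CV2], with polylogarithmic separation.**

For $d\ge2$, let $\ell$ be the least integer with $d^\ell>K$. Then (3) reduces to
$$\omega=\max\big\{1,\ \sqrt d\,\kappa^{1/(2\ell)},\ K^{1/(2\ell)}\kappa^{1/(2\ell+2)}\big\}.$$
So polylogarithmic separation already suffices when $n\ge K^2\max\{d^\ell,K^{1+1/\ell}\}$. This can be polynomially smaller than $K^3d$.

Theorem 1 rests on an estimation result that assumes no separation and nothing about the sizes of the other clusters.

**Theorem 2 (denoising).** Let $d\le K\le\sqrt n$. A polynomial-time algorithm returns $\hat\theta_1,\dots,\hat\theta_n$ such that, with probability at least $1-n^{-12}$,
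$$\|\hat\theta_a-\theta_a\|^2\le C(\log n)^{20}\omega$$
for every index $a$ in a large cluster.

The last result has no factor of $\log n$, so it also covers the partial recovery regime of [ZZ].

**Theorem 3 (minimax exponent).** Let $\varepsilon\in(0,1)$. Suppose that all clusters are large and
$$\Delta^2\ge C\varepsilon^{-3}\big[(\log K)^{20}\omega+dK/n\big].$$
Then a polynomial-time algorithm has expected misclustered fraction, up to relabelling, at most $e^{-(1-\varepsilon)\Delta^2/8}+n^{-10}$.

For example, when $n\ge\max\{K^4,dK^2\}$, the requirement $\Delta^2\gg K^7$ of [ZZ] becomes $\Delta^2\gg(\log K)^{20}$.

**Scope.** The noise must be Gaussian with known covariance. The power 20 is not optimized, and for very large $n$ the power in [LL] is better. We prove no new lower bound, and low-degree bounds are only evidence of hardness.

For $d<K$, the term $\sqrt d\,\kappa^{1/(2\ell)}$ equals the lower bound (2) when $d^{\ell-1/2}<K<d^\ell$. We expect $\omega$ to be the worst-case threshold everywhere, for the following reason. Symmetric configurations have no odd moments. Rounding $p$ up to an even integer in (2), and maximizing over the dimension of a subspace containing the means, gives (3).

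### The method

Fix an index $a$, the *anchor*. We maintain a set $S$ that contains its cluster. If $\theta_a$ is far from the average of $S$, we show how to delete a fraction $c/\log K$ of $S$ without touching that cluster. Since $|S|\ge n/K$, this can happen only $O(\log^2K)$ times.

To find a deletion, we split each observation into independent noisy views. We then look for a subspace of tensors that distinguishes a product of views of the anchor from a product of views of random members of $S$. Two ingredients give the sharp sample size.

* Either such a subspace appears, or we can trim $S$ until the tensor features have nearly bounded second moment. Moment matrices of dimension $m$ can then be estimated at the rate $\sqrt{m/n}$ (Section 3).
* Beyond order $\ell$, the search can be confined to spaces of dimension about $K^{1+1/\ell}$ (Section 4).

Building tensor subspaces one factor at a time is due to [LL]; see also [DK]. Gaussian splitting is standard [LDWR] and is used for mixtures in [DD]. Filtering with polynomial tests goes back to [DKS]. Section 5 uses the hybrid argument of [GM], and Section 4 adapts the high-degree/low-degree split of [AYZ] to subspaces.

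## 2. Preliminaries

Put $L=\log n$. "With high probability" (w.h.p.) means with probability at least $1-n^{-20}$, conditionally on the past. We use at most $n^4$ such events.

We may assume that $n$ exceeds an absolute constant $n_0$. Otherwise $\hat\theta_a=Y_a$ proves Theorem 2, and the distance test of Section 6 proves Theorem 1.

We write $\Pi_H$ for the orthogonal projection onto $H$. We write $\lambda_j$ and $s_j$ for the $j$th largest eigenvalue and singular value, taken to be zero if $j$ exceeds the dimension.

**Views.** Draw independent $g_i^{1},\dots,g_i^{\nu}\sim N(0,I_d)$, with average $\bar g_i$. The vectors
$$Y_i+\sqrt\nu\,(g_i^v-\bar g_i),\qquad v=1,\dots,\nu,$$
are jointly Gaussian and uncorrelated. Hence they are independent $N(\theta_i,\nu I_d)$. We thus obtain $\nu$ independent noisier copies of the whole data set, called *views*. A *fresh* view is one not used before.

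**Standard facts.**

**(F1)** If $G$ is a $p\times q$ standard Gaussian matrix, then $\|G\|\le\sqrt p+\sqrt q+\sqrt{2u}$ with probability at least $1-e^{-u}$. Also $\|G^\top G-pI\|\le C(\sqrt{p(q+u)}+q+u)$ with probability at least $1-2e^{-u}$ [V].

**(F2)** Let $f\ge0$ be a nonzero polynomial of degree at most $2r$ in Gaussian variables. For $q\ge2$, hypercontractivity gives $\|f\|_q\le(Cq)^r\,\mathbb Ef$ [J]. The Carbery–Wright inequality gives $\mathbb P(f\le\epsilon^{2r}\mathbb Ef)\le Cr\epsilon$ [CW].

**(F3)** Let $X_i$ be independent centred $m\times m$ matrices, with $m\le n$ and $\|X_i\|\le b$. Suppose that $\|\sum\mathbb EX_iX_i^\top\|$ and $\|\sum\mathbb EX_i^\top X_i\|$ are at most $v$. Then $\|\sum X_i\|\le C(\sqrt{vL}+bL)$ with probability at least $1-n^{-30}$ [T].

Set $\Lambda=C_0L^2$, where $C_0$ is a sufficiently large constant.

**Lemma 4.** Let $(u_i,v_i)$ be at most $n$ independent pairs of random vectors in $\mathbb R^m$, where $m\le n$. Suppose that their coordinates are polynomials of degree at most $r\ge1$ in Gaussian variables. Suppose also that
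$$\mathbb E\|u_i\|^2,\ \mathbb E\|v_i\|^2\le B,\qquad \Big\|\sum_i\mathbb Eu_iu_i^\top\Big\|,\ \Big\|\sum_i\mathbb Ev_iv_i^\top\Big\|\le A.$$
Then w.h.p.
$$\Big\|\sum_i(u_iv_i^\top-\mathbb Eu_iv_i^\top)\Big\|\le\Lambda^r(\sqrt{AB}+B).$$

*Proof.* Take $q=50L$ and $B'=e(Cq)^rB$. Let $E_i$ be the event that $\|u_i\|^2\le B'$ and $\|v_i\|^2\le B'$. By (F2) and Markov's inequality, $\mathbb P(E_i^c)\le2n^{-50}$. By Cauchy–Schwarz and (F2), replacing $u_iv_i^\top$ by $X_i=u_iv_i^\top\mathbf 1_{E_i}$ changes its expectation by at most $B'/n$.

Moreover,
$$\|X_i\|\le B',\qquad \mathbb EX_iX_i^\top\preceq B'\,\mathbb Eu_iu_i^\top,\qquad \mathbb EX_i^\top X_i\preceq B'\,\mathbb Ev_iv_i^\top.$$
Apply (F3) to $X_i-\mathbb EX_i$. The total error is at most $C(\sqrt{AB'L}+B'L)$, which gives the claim. ∎

## 3. Tests and compression

In Sections 3–5 we assume $2\le d\le K\le\sqrt n$. (For $d=1$, Theorem 2 holds with $\hat\theta_a=Y_a$.) Put
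$$t=\lfloor\log_2K\rfloor+1,\qquad\eta=(10t)^{-1/2}.$$
Then $2\le\ell\le t$. Fix an anchor $a$ whose cluster $G$ is large.

In Sections 3 and 4 we are given a set $S\supseteq G$ and views $y_i\sim N(x_i,\sigma^2I_d)$ for $i\in S$. The $x_i$ are obtained from the $\theta_i$ by a common translation and scaling. A *fresh tensor* of order $r$ is
$$\Psi_i=y_i^{1}\otimes\dots\otimes y_i^{r},$$
formed from $r$ fresh views. It satisfies $\mathbb E\Psi_i=x_i^{\otimes r}$.

A *test* is a subspace $H\subseteq(\mathbb R^d)^{\otimes r}$ with $1\le r\le t$. It *fires* on a tensor $\Psi$ if
$$\|\Pi_H\Psi\|^2>10\dim H.$$
It is a *witness* if it fires on a fresh $\Psi_a$ with probability at least $1/3$. By (F2) with $\epsilon=\Lambda^{-1/2}$,
$$\mathbb E\|\Pi_H\Psi_i\|^2>10\Lambda^r\dim H\quad\Longrightarrow\quad\mathbb P(H\text{ fires on }\Psi_i)\ge0.9.\tag{4}$$

**Procedure Compress$(V)$.** The input is a subspace $V\subseteq(\mathbb R^d)^{\otimes r}$ of dimension $m\le n$. Write $\psi_i=\Pi_V\Psi_i$. Start with a temporary set $T=S$.

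1. For $h=m,\lfloor m/2\rfloor,\lfloor m/4\rfloor,\dots,1$:
   * Using fresh tensors, let $H\subseteq V$ be the span of the top $h$ eigenvectors of $\hat\Sigma=\frac1n\sum_{i\in T}\psi_i\psi_i^\top$. Record $H$ as a test.
   * Take $\lceil CL\rceil$ further fresh tensors. Delete $i$ from $T$ if $H$ fires on at least half of its tensors.
2. Using two fresh tensors, form $\hat M=\frac1{2n}\sum_{i\in T}(\psi_i\psi_i'^\top+\psi_i'\psi_i^\top)$. Return the span $W\subseteq V$ of its top $\min\{K,m\}$ eigenvectors.

The procedure uses $O(L^3)$ views.

**Lemma 5.** With high probability, either a recorded test is a witness, or
$$\|(\Pi_V-\Pi_W)x_a^{\otimes r}\|^2\le\Lambda^{4r}K\sqrt{m/n}.$$

*Proof.* The claim is trivial if $m\le K$, so let $m>K$. By Hoeffding's inequality, w.h.p. every firing frequency is within $1/7$ of the corresponding probability. If no recorded test is a witness, no member of $G$ is ever deleted. By (4), every $i$ that survives the test $H$ satisfies
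$$\mathbb E\|\Pi_H\Psi_i\|^2\le10\Lambda^rh.\tag{5}$$
The first test is $H=V$. After it, $\mathbb E\|\psi_i\|^2\le10\Lambda^rm$ for all $i\in T$.

*Trimming bounds the second moment.* Put $b=\Lambda^{4r}$ and $J=\lceil\log_2n\rceil+1$. There are at most $J$ stages. Let $\Sigma$ and $\Sigma'$ be the values of $\frac1n\sum_{i\in T}\mathbb E\psi_i\psi_i^\top$ before and after stage $h$, as operators on $V$. Then $\Sigma'\preceq\Sigma$. We claim that
$$\lambda_{\lfloor h/2\rfloor+1}(\Sigma')+b\le(1+4/J)\,\big(\lambda_{h+1}(\Sigma)+b\big).\tag{6}$$

At any stage after the first, apply Lemma 4 to $u_i=v_i=(\Sigma+bI)^{-1/2}\psi_i$, with $A=n$ and $B=10n\Lambda^{-3r}$. The error divided by $n$ is at most $\sqrt{10}\,\Lambda^{-r/2}+10\Lambda^{-2r}\le1/J$. Hence
$$(1-1/J)(\Sigma+bI)\preceq\hat\Sigma+bI\preceq(1+1/J)(\Sigma+bI).$$
So every unit vector $v\in V$ orthogonal to $H$ satisfies
$$v^\top\Sigma'v+b\le\frac{\lambda_{h+1}(\hat\Sigma)+b}{1-1/J}\le(1+3/J)\big(\lambda_{h+1}(\Sigma)+b\big).\tag{7}$$
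At the first stage there is no such $v$. Now write
$$\Sigma'=\Sigma'^{1/2}\Pi_H\Sigma'^{1/2}+\Sigma'^{1/2}(I-\Pi_H)\Sigma'^{1/2}.$$
By (5), the first term has trace at most $10\Lambda^rh$. So its eigenvalue of index $\lfloor h/2\rfloor+1$ is at most $20\Lambda^r\le b/J$. The second term has the same norm as $(I-\Pi_H)\Sigma'(I-\Pi_H)$, which (7) bounds. Weyl's inequality gives (6).

Initially $\lambda_{m+1}(\Sigma)=0$. Iterating (6), the final set $T$ satisfies
$$\Big\|\frac1n\sum_{i\in T}\mathbb E\psi_i\psi_i^\top\Big\|\le e^4b.$$

*Estimating the signal.* The expectation of $\hat M$ is
$$M=\frac1n\sum_{i\in T}(\Pi_Vx_i^{\otimes r})(\Pi_Vx_i^{\otimes r})^\top.$$
It has rank at most $K$. Apply Lemma 4 with $A=ne^4b$ and $B=10\Lambda^rm$. Since $m\le n$, this gives
$$\|\hat M-M\|\le C\Lambda^{7r/2}\sqrt{m/n}\le\tfrac12\Lambda^{4r}\sqrt{m/n}.$$
Let $v\in V$ be a unit vector orthogonal to $W$. Since $G\subseteq T$ and $|G|\ge n/K$,
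$$\frac1K\langle v,x_a^{\otimes r}\rangle^2\le v^\top Mv\le\lambda_{K+1}(\hat M)+\|\hat M-M\|\le2\|\hat M-M\|.$$
Maximizing over $v$ proves the lemma. ∎

## 4. Finding a witness

**Proposition 6.** Using $O(L^5)$ views and polynomial time, one can produce a list of $O(L^3)$ tests with the following property. If
$$\|x_a\|^2\ge\Lambda^4\eta^{-3}\omega,\tag{8}$$
then w.h.p. the list contains a witness. Each test can be evaluated on a product of vectors in polynomial time.

*Proof.* Put $D=K^{1/\ell}$. Write $\operatorname{tr}_{\rm last}$ for the partial trace over the last tensor factor.

**Construction.** Run Compress on $(\mathbb R^d)^{\otimes\ell}$, which has dimension $d^\ell\le Kd\le n$. Let $P_\ell$ be the projection onto its output.

For $j=\ell,\dots,1$, let $P_{j-1}$ be the spectral projection of $\operatorname{tr}_{\rm last}P_j$ onto the eigenvalues greater than $D$. The partial trace is positive semidefinite and has trace $\operatorname{rank}P_j$. Hence $\operatorname{rank}P_j\le D^j$ by downward induction. In particular $\operatorname{tr}P_1\le D$, so $P_0=0$ on $(\mathbb R^d)^{\otimes0}=\mathbb R$.

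For each $j\in\{1,\dots,\ell\}$ we build a separate chain of subspaces. Start with $W_{j-1}=\ker P_{j-1}$, which has dimension at most $d^{\ell-1}\le K$. For $r=j,\dots,t$:

1. Put $U_r=W_{r-1}\otimes\mathbb R^d$.
2. Let $\tilde P_r$ be the projection on $(\mathbb R^d)^{\otimes r}$ that acts as $P_j$ on the factors $1,\dots,j-1,r$ and as the identity on the others.
3. Let $V_r\subseteq U_r$ be spanned by the eigenvectors of $\Pi_{U_r}\tilde P_r\Pi_{U_r}$ with eigenvalue greater than $\eta^{2j}$.
4. Put $W_r=\mathrm{Compress}(V_r)$. This is allowed because $\dim V_r\le Kd\le n$.

The list consists of all recorded tests and the last space $W_t$ of each chain. There are $O(L^2)$ calls to Compress, which gives the stated counts.

**Dimensions.** By induction, $W_{r-1}\subseteq\ker P_{j-1}\otimes(\mathbb R^d)^{\otimes(r-j)}$. On $\ker P_{j-1}$ we have $\operatorname{tr}_{\rm last}P_j\preceq DI$. Therefore
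$$\operatorname{tr}(\Pi_{U_r}\tilde P_r)=\operatorname{tr}\Big(\Pi_{W_{r-1}}\big((\operatorname{tr}_{\rm last}P_j)\otimes I\big)\Big)\le KD.$$
It follows that $\dim V_r\le\min\{d^r,KD\eta^{-2j}\}$.

For $r\le\ell$ we have $d_r=d$, so (3) gives $K^2d^r/n\le\omega^{2r}$. Also $d_{\ell+1}=D$ and $D^{\ell+1}=KD$. So for $r>\ell$,
$$K^2\cdot KD/n\le\omega^{2\ell+2}\le\omega^{2r}.$$
Thus every call to Compress, of order $r$ and dimension $m$, satisfies
$$K\sqrt{m/n}\le(\omega/\eta)^r.$$

**One chain retains the anchor.** Assume (8), and suppose that no recorded test is a witness. Put $u=x_a/\|x_a\|$. By Lemma 5, w.h.p. every call to Compress satisfies
$$\|(\Pi_V-\Pi_W)u^{\otimes r}\|^2\le\Big(\frac{\Lambda^4\omega}{\eta\|x_a\|^2}\Big)^r\le\eta^{2r}.\tag{9}$$

Let $e_j=\|(I-P_j)u^{\otimes j}\|$. Then $e_0=1$, and $e_\ell\le\eta^\ell$ by (9). Take the least $j\ge1$ with $e_j\le\eta^j$. Then $e_{j-1}\ge\eta^{j-1}$.

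Consider the chain with this index $j$, and put $\Pi=\Pi_{U_r}-\Pi_{V_r}$. By the definition of $V_r$,
$$\|\Pi\tilde P_r\|^2=\|\Pi\tilde P_r\Pi\|\le\eta^{2j}.$$
Also $\|(I-\tilde P_r)u^{\otimes r}\|=e_j\le\eta^j$. Hence $\|\Pi u^{\otimes r}\|\le2\eta^j$.

We have $W_r\subseteq V_r\subseteq U_r$ and $\|\Pi_{U_r}u^{\otimes r}\|=\|\Pi_{W_{r-1}}u^{\otimes(r-1)}\|$. Pythagoras' theorem and (9) give
$$\|\Pi_{W_r}u^{\otimes r}\|^2\ge\|\Pi_{W_{r-1}}u^{\otimes(r-1)}\|^2-4\eta^{2j}-\eta^{2r}.$$
The initial value is $e_{j-1}^2\ge\eta^{2j-2}$, and each step loses at most $5\eta^{2j}$. Thus
$$\|\Pi_{W_t}u^{\otimes t}\|^2\ge\eta^{2j-2}(1-5t\eta^2)=\tfrac12\eta^{2j-2}\ge\eta^{2t}.$$
By Jensen's inequality, (8) and $2^t>K$,
$$\mathbb E\|\Pi_{W_t}\Psi_a\|^2\ge\big(\eta^2\|x_a\|^2\big)^t\ge\Lambda^{4t}>10\Lambda^tK.$$
By (4), $W_t$ is a witness.

**Running time.** The $P_j$ are explicit matrices of size at most $n$. Store $W_r$ as a matrix $O_r$ whose orthonormal columns express a basis of $W_r$ in the basis of $W_{r-1}\otimes\mathbb R^d$. It has at most $Kd$ rows and $K$ columns. The coordinates of $\Pi_{W_r}(y^1\otimes\dots\otimes y^r)$ follow from the recursion $z_r=O_r^\top(z_{r-1}\otimes y^r)$. The space $V_r$ and the tests are stored in the same basis of $U_r$.

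For step 3, write $P_j=\sum_{\alpha,\beta\le d}P^{\alpha\beta}\otimes E_{\alpha\beta}$, where the $E_{\alpha\beta}$ are the matrix units. Let $A_r^{\alpha\beta}$ be the matrix of $\Pi_{W_r}(P^{\alpha\beta}\otimes I)\Pi_{W_r}$ in the basis of $W_r$. It is explicit for $r=j-1$, and
$$A_r^{\alpha\beta}=O_r^\top(A_{r-1}^{\alpha\beta}\otimes I_d)O_r.$$
The matrix needed in step 3 is $\sum_{\alpha,\beta}A_{r-1}^{\alpha\beta}\otimes E_{\alpha\beta}$. So no matrix of size larger than $n$ is formed. ∎

## 5. Proof of Theorem 2

Create $\nu=\lceil CL^7\rceil$ views. Fix the anchor $a$ and start with $S=\{1,\dots,n\}$. Each *round* consists of the three steps below. We show that w.h.p. they preserve $G\subseteq S$. In particular,
$$|S|\ge n/K\ge\sqrt n\ge d.$$

### Step A: bound the covariance

Let $N=|S|$ at the start of the round. For $h=d,\lfloor d/2\rfloor,\dots,1$, do the following.

* Using a fresh view, let $\Pi$ project onto the top $h$ principal directions of the centred data in the current set $S$.
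* Using another fresh view $(y_i)$, keep $i$ in $S$ only if $\|\Pi(y_i-y_a)\|\le\delta_h$, where $\delta_h=20\sqrt{\nu hL}$.

By (F1), w.h.p. all of $G$ is kept, and every kept $i$ satisfies $\|\Pi(\theta_i-\theta_a)\|\le2\delta_h$.

Let $X$ and $X'$ be the centred matrices with rows $\theta_i$, $i\in S$, before and after stage $h$. By (F1), the noise matrix of the first view has norm at most $3\sqrt{\nu N}$ w.h.p. Hence
$$\|X(I-\Pi)\|\le s_{h+1}(X)+6\sqrt{\nu N}.$$
The matrix $X'$ is obtained from $X$ by deleting rows and recentring. Both operations multiply on the left by a contraction, so the same bound holds for $X'(I-\Pi)$. Also $\|X'\Pi\|_F^2\le4N\delta_h^2$. By Weyl's inequality,
$$s_{\lfloor h/2\rfloor+1}(X')\le s_{h+1}(X)+C\sqrt{\nu NL}.$$
Initially $s_{d+1}(X)=0$, and there are $O(L)$ stages. So the final centred matrix has squared norm at most $C\nu NL^3$.

If now $|S|\le N/2$, end the round. Otherwise let $\bar y$ be the average over $S$ of a fresh view. With high probability it is within $3\sqrt\nu$ of the average of the $\theta_i$ over $S$.

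For the rest of the round, subtract $\bar y$ from every view and divide by $\tau$, where $\tau^2=C\nu L^3$. The views become $N(x_i,\sigma^2I_d)$, with $x_i=(\theta_i-\bar y)/\tau$ and $\sigma^2=\nu/\tau^2$. If the constant in $\tau$ is large enough, the law
$$Q=\frac1{|S|}\sum_{i\in S}N(x_i,\sigma^2I_d)\qquad\text{satisfies}\qquad\mathbb E_{y\sim Q}\,yy^\top\preceq I.\tag{10}$$

### Step B: find a test or stop

Run Proposition 6. Using $O(L^2)$ fresh views, estimate to within $0.01$ the probability that each listed test fires on $\Psi_a$.

If all estimates are below $0.3$, stop and return $\hat\theta_a=\bar y$. In this case the list contains no witness, so w.h.p. (8) fails. Therefore
$$\|\hat\theta_a-\theta_a\|^2\le\tau^2\Lambda^4\eta^{-3}\omega\le CL^{10}L^8L^{3/2}\omega\le CL^{20}\omega.\tag{11}$$

Otherwise choose a test $H$ whose estimate is at least $0.3$, and let $r$ be its order.

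### Step C: use the test to shrink $S$

Let $A_1,\dots,A_r\sim N(x_a,\sigma^2I_d)$ and $B_1,\dots,B_r\sim Q$ be independent. Let $p_s$ be the probability that $H$ fires on
$$A_1\otimes\dots\otimes A_s\otimes B_{s+1}\otimes\dots\otimes B_r.$$
By the choice of $H$, $p_r\ge1/4$. By (10), the tensor $B_1\otimes\dots\otimes B_r$ has second moment matrix at most $I$. Markov's inequality then gives $p_0\le1/10$.

Let $\phi(x)$ be the probability that $H$ fires on
$$A_1\otimes\dots\otimes A_{s-1}\otimes y\otimes B_{s+1}\otimes\dots\otimes B_r,$$
where $s$ is uniform on $\{1,\dots,r\}$ and $y\sim N(x,\sigma^2I_d)$, independently of the rest. By telescoping,
$$\phi(x_a)-\frac1{|S|}\sum_{i\in S}\phi(x_i)=\frac1r\sum_{s=1}^r(p_s-p_{s-1})\ge\gamma,\qquad\text{where }\gamma=\frac1{8t}.\tag{12}$$

We can simulate the experiment defining $\phi(x_i)$ with $r$ fresh views, one per factor. From each view we take row $a$, row $i$ or a uniformly random row of $S$, as required. With $O(L/\gamma^2)$ repetitions, hence $O(L^4)$ views, we obtain estimates satisfying $|\hat\phi_i-\phi(x_i)|\le\gamma/8$ for all $i\in S$ w.h.p.

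Delete $i$ from $S$ if $\hat\phi_i<\hat\phi_a-\gamma/4$, and end the round. No member of $G$ is deleted. Every $i$ with $\phi(x_i)<\phi(x_a)-\gamma/2$ is deleted. Since $0\le\phi\le1$, (12) shows that such indices make up at least a fraction $\gamma/2$ of $S$.

### Conclusion

Each round that does not stop multiplies $|S|$ by at most $1-1/(16t)$. Since $|S|\ge n/K$ throughout, the algorithm stops within $16t\log K+1$ rounds, and then (11) holds. Each round uses $O(L^5)$ views, with a constant independent of $\nu$. So $\nu=\lceil CL^7\rceil$ views suffice.

Run this for every index $a$, returning $Y_a$ if the round limit is exceeded. A union bound over the anchors in large clusters proves Theorem 2. ∎

## 6. Proof of Theorem 1

We need a standard bound for principal component analysis.

**Lemma 7.** Let $d>K$, and let $Y$ be the $n\times d$ data matrix. Let $\Pi$ project onto the top $K$ eigenvectors of $Y^\top Y$. Then w.h.p. every $a$ in a large cluster satisfies
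$$\|(I-\Pi)\theta_a\|^2\le CK\Big(\sqrt{\tfrac{d+L}n}+\tfrac{d+L}n\Big).$$

*Proof.* Write $Y=\Theta+Z$ and $A=\Theta^\top\Theta$. Let $Z_0$ be the projection of $Z$ onto the column space of $\Theta$, which has dimension at most $K$. For every $v$,
$$2|\langle\Theta v,Zv\rangle|\le\tfrac12\|\Theta v\|^2+2\|Z_0v\|^2.$$
Put $e=C(\sqrt{n(d+L)}+d+L)$. By (F1), w.h.p.
$$\tfrac12A-eI\preceq Y^\top Y-nI\preceq\tfrac32A+eI.$$
Since $A$ has rank at most $K$, we get $\lambda_{K+1}(Y^\top Y-nI)\le e$. So every unit $v\in\ker\Pi$ satisfies $v^\top Av\le4e$. The claim follows from $A\succeq(n/K)\theta_a\theta_a^\top$. ∎

Now assume $\Delta^2\ge\Gamma\omega$, where $\Gamma=C_1L^{20}$ and $C_1$ is large. Each of Cases 3 and 4 reduces to the preceding case and loses only a constant factor in $\Gamma$.

**Case 1: $n<K^2$ or $n\le n_0$.** Here $\omega\ge c\sqrt d$. By Gaussian and chi-square tail bounds, w.h.p. all pairs $i\ne j$ satisfy
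$$\big|\|Y_i-Y_j\|^2-2d-\|\theta_i-\theta_j\|^2\big|\le\tfrac12\|\theta_i-\theta_j\|^2+CL\sqrt d.$$
Thresholding the pairwise distances recovers the partition.

In the remaining cases $n\ge K^2$.

**Case 2: $d\le K$.** Theorem 2 estimates every $\theta_i$ to within a known radius $\rho<\Delta/4$. Then $i$ and $j$ are in the same cluster exactly when $\|\hat\theta_i-\hat\theta_j\|\le2\rho$.

**Case 3: $K<d\le n$.** Make two views and rescale them to unit noise. Compute the projection of Lemma 7 from the first and apply it to the second. Each mean moves by a squared distance of at most $CL\sqrt{dK^2/n}\le CL\omega$.

Conditionally on the first view, we now have an instance in dimension $K$ with the same clusters. Its squared separation is at least $c\Gamma\omega\ge c\Gamma\,\omega(n,K,K)$. Apply Case 2.

**Case 4: $d>n$.** Make two views, and let $\Pi$ project onto the row space of the first. This space has dimension $n$ almost surely.

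Let $\delta$ be the difference of two distinct means. The row space contains the difference of the two cluster averages. This equals $\delta+\zeta$, where $\zeta\sim N(0,s^2I_d)$ and $s^2\le4K/n$. With high probability, $|\langle\delta,\zeta\rangle|\le\|\delta\|^2/2$ and $\|\zeta\|^2\le CdK/n$. Since $\|\delta\|^2\ge\Gamma K\sqrt{d/n}$,
$$\|\Pi\delta\|^2\ge\frac{\langle\delta,\delta+\zeta\rangle^2}{\|\delta+\zeta\|^2}\ge c\min\Big\{\|\delta\|^2,\ \frac{n\|\delta\|^4}{dK}\Big\}\ge c\Gamma K.$$
As $\omega(n,n,K)=K$, Case 3 applies to the projected and rescaled second view. ∎

## 7. Proof of Theorem 3

If $n\le\max\{K^6,n_0\}$, then $\log n\le C\log K$ and Theorem 1 applies. Assume otherwise, and put
$$\rho^2=C\big[(\log K)^{20}+\sqrt{dK^2/n}+dK/n\big].$$

**Claim.** If $\Delta>12\rho$, then w.h.p. we can compute a list with exactly one point for each distinct mean, within $3\rho$ of that mean.

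*Proof.* Make two views. If $d>K$, project the second using the projection of Lemma 7 computed from the first. Since $K^2L\le n$, this moves each mean by at most $\rho/2$. The dimension is now at most $K$.

From the second view, draw $\lceil CL\rceil$ successive blocks of $n_1=(4K)^4$ indices, uniformly without replacement. Together they use at most $n/(2K)$ indices. So each cluster always makes up at least a fraction $1/(2K)$ of the unused indices. By Hoeffding's inequality for sampling without replacement, a block contains at least $n_1/(4K)$ members of every cluster with conditional probability at least $0.95$.

Apply Theorem 2 to each block, with $4K$ in place of $K$. For these parameters $\omega=1$. The noise in a block is independent of the earlier blocks. So, with conditional probability at least $0.9$, the set of estimates from a block is within Hausdorff distance $\rho$ of the set of means. With high probability this holds for more than half of the blocks.

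Choose a block whose set of estimates is within Hausdorff distance $2\rho$ of more than half of these sets. Such a block exists, and its set is within $3\rho$ of the set of means. Since $\Delta>12\rho$, a maximal subset with pairwise distances greater than $6\rho$ has exactly one point for each mean. ∎

Put $\alpha=\varepsilon/4$, draw independent $g_i\sim N(0,I_d)$, and set
$$Y_i'=Y_i+\sqrt{\tfrac{1-\alpha}\alpha}\,g_i,\qquad Y_i''=Y_i-\sqrt{\tfrac\alpha{1-\alpha}}\,g_i.$$
These are independent, with noise variances $1/\alpha$ and $1/(1-\alpha)$.

Apply the claim to $\sqrt\alpha\,Y'$. By the assumption on $\Delta$, w.h.p. we obtain each mean to within $3\rho/\sqrt\alpha\le\varepsilon\Delta/32$. Assign each $Y_i''$ to the nearest estimated mean.

Condition on $Y'$. Assigning $i$ to a given wrong mean requires the noise of $Y_i''$ to be at least $(1-\varepsilon/8)\Delta/2$ in a fixed direction. So $i$ is misclustered with probability at most
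$$K\exp\Big(-(1-\alpha)(1-\varepsilon/8)^2\frac{\Delta^2}8\Big)\le Ke^{-(1-\varepsilon/2)\Delta^2/8}\le e^{-(1-\varepsilon)\Delta^2/8}.$$
The last step uses $\log K\le\varepsilon\Delta^2/16$. Adding the failure probability of the claim completes the proof. ∎
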